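# Inference for Matérn Gaussian Processes on Compact Riemannian Manifolds under Arbitrary Sampling Designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Matérn covariogram is a standard model for Gaussian processes on Euclidean spaces and on compact Riemannian manifolds. Likelihood theory for its smoothness parameter under fixed-domain asymptotics has required regularly spread observations. We develop a theory for arbitrary locations, in every dimension, in which the packing numbers $N(S,r)$ of the observation set $S$ replace the dimension of the domain. We characterise the equivalence of two Matérn measures on any infinite set $S$: the smoothness and the microergodic variance are always identifiable, and the decay parameter is identifiable exactly when $\int_0^1N(S,r)r^3\,dr=\infty$. The joint maximum likelihood estimate is consistent for every identifiable parameter. Its smoothness component has error of order $n^{-1/2}$, with exponential tails, uniformly over all sets of $n$ points. We establish joint asymptotic normality under a weak separation condition that independent random locations satisfy. Regular and random designs are studied as examples, with optimal rates and an explicit limit in dimension four.

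## 1. Introduction

Gaussian processes describe dependence in spatial statistics and serve as priors for unknown functions in machine learning. In both uses, the covariogram is usually fitted by maximum likelihood to one realisation, observed wherever measurements happen to exist. Such locations are often clustered, or concentrated near curves and surfaces. This article asks what can be learned about a Matérn covariogram from noise-free observations when nothing is assumed about their arrangement.

The Matérn family has a variance $\sigma^2$, a decay parameter $\alpha$ and a smoothness $\nu$. The stochastic differential equation of Whittle (1963) extends it to compact Riemannian manifolds (Lindgren et al., 2011; Borovitskiy et al., 2020). Li et al. (2023, Theorem 4) determined when two such Gaussian measures are equivalent, given observation of the whole manifold. The smoothness and a microergodic variance $\tau$ are always identifiable, and $\alpha$ is identifiable precisely when the dimension $d$ is at least four. For $d\le3$ and known $\nu$, they proved that the maximum likelihood estimate of $\tau$ is consistent and conjectured that it is asymptotically normal.

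Later work has allowed $\nu$ to be unknown. Korte-Stapff et al. (2025) proved consistency of its maximum likelihood estimate on closed manifolds for quasi-uniform designs. They suggested that any sequence of sites should suffice, and left this open. In $\mathbb R^d$, Simas and Wallin (2026) proved asymptotic normality of the maximum likelihood estimate of $(\tau,\nu)$ on regular grids, with $\alpha$ held fixed. Castruccio (2026) gave asymptotically normal closed-form estimators, including one for $\alpha$ when $d\geq 4$, from continuous or gridded data.

The present article removes these restrictions on the design, both on manifolds and in $\mathbb R^d$. Our basic tool is a substitute for Weyl's law that holds on every finite set (Section 3.1). With it we obtain a necessary and sufficient condition for equivalence on an arbitrary observation set (Section 3.2). We then bound the error of the joint maximum likelihood estimate of all three parameters uniformly over all designs (Section 3.3). For Gaussian data this answers the question of Korte-Stapff et al. (2025), with the rate $n^{-1/2}$. Next we prove joint asymptotic normality, assuming only that no two sites are closer than $\exp\{-o(n^{1/4})\}$, and we also prove the conjecture of Li et al. (2023) (Section 3.4). Finally, we specialise to quasi-uniform and random designs (Section 4). All proofs are in the appendices.

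## 2. Gaussian processes in Euclidean spaces

With $s=\nu+d/2$, the Matérn covariogram on $\mathbb R^d$ can be written as
$$k_\theta(x,x')=\frac{\tau}{(2\pi)^d}\int_{\mathbb R^d}\frac{e^{i\omega\cdot(x-x')}}{(\alpha^2+|\omega|^2)^{s}}\,d\omega,\qquad \tau=\frac{(4\pi)^{d/2}\Gamma(s)}{\Gamma(\nu)}\,\sigma^2\alpha^{2\nu},\tag{1}$$
where $\theta=(\tau,\alpha,\nu)$.

### 2.1 Identifiability

Fix $\nu$ and a bounded domain with interior. For $d\le3$, two Matérn measures are equivalent exactly when they share $\tau$ (Zhang, 2004). The decay parameter is identifiable for $d\ge5$ (Anderes, 2010) and for $d=4$ (Pillai, 2026). Bolin and Kirchner (2023) treat operators with boundary conditions, and Castruccio (2026) treats general spectral densities with power-law expansions. The results that identify $\alpha$ all assume that the field is observed throughout an open set.

### 2.2 Parameter estimation

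For known $\nu$ and $d\le3$, the maximum likelihood estimate of $\tau$ is asymptotically normal whether $\alpha$ is misspecified or estimated (Du et al., 2009; Wang and Loh, 2011; Kaufman and Shaby, 2013). For unknown $\nu$, Stein (1999, Section 6.7) conjectured the joint limit for periodic gridded data. Petit (2025) established such a limit on the circle, and Simas and Wallin (2026) on Euclidean grids. Loh et al. (2021) used quadratic variations under stratified, random and deformed lattice sampling.

According to Castruccio (2026), Qaqish et al. (2026) prove asymptotic normality of the joint maximum likelihood estimate for scattered observations with measurement error. That is a different experiment, with different rates.

## 3. Gaussian processes on compact Riemannian manifolds

Let $\mathcal M$ be a smooth, connected, compact Riemannian manifold without boundary, of dimension $d$ and volume $V_{\mathcal M}$. Let $0=\lambda_0\le\lambda_1\le\cdots$ be the eigenvalues of $-\Delta$, with orthonormal eigenfunctions $f_l$.

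### 3.1 Matérn covariogram and packing numbers

**Definition 1.** The Matérn covariogram on $\mathcal M$ is
$$k_\theta(x,x')=\tau\sum_{l\ge0}(\alpha^2+\lambda_l)^{-s}f_l(x)f_l(x'),\qquad s=\nu+d/2 .$$

In the notation of Li et al. (2023), $\tau=\sigma^2/C_{\nu,\alpha}$. Throughout, the domain $\mathcal D$ is either $\mathcal M$, or a compact convex subset of $\mathbb R^d$ with interior, equipped with (1). The process $Z$ is centred Gaussian with covariogram $k_\theta$ and law $P_\theta$. The parameter space is
$$\Theta=(0,\infty)\times[\alpha_-,\alpha_+]\times[\nu_-,\nu_+],\qquad 0<\alpha_-<\alpha_+,\quad 0<\nu_-<\nu_+ ,$$
and $s_\pm=\nu_\pm+d/2$. Unless we say otherwise, the positive constants $c,C,n_0$ depend only on $\mathcal D$ and $\Theta$. In particular, they do not depend on the design.

**Definition 2.** For $S\subset\mathcal D$, let $N(S,r)$ be the largest number of points of $S$ at mutual distances at least $r$. Put
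$$J(S)=\int_0^1N(S,r)\,r^3\,dr .$$
For a set $X$ of $n$ points, put
$$T(X)=\inf_{0<r\le1}\left\{\frac1{\sqrt{N(X,r)}}+\frac{\log(e/r)}{\sqrt n}\right\}.$$

Let $\Sigma_\theta$ be the covariance matrix of $Z$ on a finite set $X$. For $v\in\mathbb R^X\setminus\{0\}$, let $\mu_v$ be the spectral measure of $\sum_xv_x\delta_x$ for $-\Delta$. On $\mathcal M$, it puts mass $\{\sum_xv_xf_l(x)\}^2$ at $\lambda_l$. On $\mathbb R^d$, it is the image of $(2\pi)^{-d}|\sum_xv_xe^{i\omega\cdot x}|^2d\omega$ under $\omega\mapsto|\omega|^2$. In both cases $\mu_v\ne0$ and
$$v^\top\Sigma_\theta v=\tau e^{\psi_{\alpha,v}(s)},\qquad \psi_{\alpha,v}(s)=\log\int(\alpha^2+\lambda)^{-s}\,d\mu_v(\lambda).$$
The function $\psi_{\alpha,v}$ is finite and convex on $(d/2,\infty)$. Hence
$$\Lambda_{\alpha,s}(v)=-\psi_{\alpha,v}'(s)$$
is non-increasing in $s$. It is a weighted mean of $\log(\alpha^2+\lambda)$, so it measures the logarithmic frequency of the contrast $v$. It is at least $\log\alpha_-^2$.

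**Lemma 3.** *There is a constant $C_0\ge1$ with the following property. Let $X\subset\mathcal D$ be finite, let $y\ge0$, and write $N(y)=N(X,e^{-y/2})$. Then there are subspaces $E_y,F_y\subset\mathbb R^X$ with*
$$\dim E_y=N(y),\qquad \operatorname{codim}F_y\le C_0N(y),$$
*such that, for all $\alpha\in[\alpha_-,\alpha_+]$ and $s\in[s_-,s_++2]$,*
$$\Lambda_{\alpha,s}\le y+C_0\ \text{ on }E_y\setminus\{0\},\qquad \Lambda_{\alpha,s}\ge y-C_0\ \text{ on }F_y\setminus\{0\}.$$

*Proof.* See Appendix A. ∎

Thus the number of degrees of freedom below frequency $1/r$ is comparable to $N(X,r)$, for every design. The two ingredients come from approximation theory. The bound on $E_y$ is an inverse inequality of the kind in Narcowich et al. (2006). The space $F_y$ is defined by local vanishing moments, as in Tausch and White (2003) and Harbrecht and Multerer (2022).

### 3.2 Identifiability

Let $\ell_1,\dots,\ell_n$ be the logarithms of the eigenvalues of $\Sigma_{\theta'}^{-1}\Sigma_\theta$, and put
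$$\delta_X(\theta,\theta')=\Big(\sum_k\ell_k^2\Big)^{1/2}.$$
This is the usual Riemannian distance between the positive definite matrices $\Sigma_\theta$ and $\Sigma_{\theta'}$ (Bhatia, 2007, Chapter 6). The next lemma takes over the role of the series test of Li et al. (2023).

**Lemma 4.** *Let $X\subset\mathcal D$ have $n$ points, and let $\theta,\theta'\in\Theta$.*

*(i) If $\tau=\tau'$ and $\nu=\nu'$, then $\delta_X(\theta,\theta')\le C\sqrt{J(X)}\,|\alpha-\alpha'|$.*

*(ii) If $n\ge n_0$, then*
$$\sqrt n\,|\nu-\nu'|+\sqrt{J(X)}\,|\alpha-\alpha'|+\frac{|\log(\tau/\tau')|}{T(X)}\le C\{\delta_X(\theta,\theta')+|\alpha-\alpha'|\}.$$

*Proof.* See Appendix B. ∎

**Theorem 5.** *Let $S\subset\mathcal D$ be any infinite set. Let $P_i$, $i=1,2$, be the law of $\{Z(x):x\in S\}$ under $(\tau_i,\alpha_i,\nu_i)$.*

*(A) If $J(S)<\infty$, then $P_1\equiv P_2$ if and only if $\tau_1=\tau_2$ and $\nu_1=\nu_2$.*

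*(B) If $J(S)=\infty$, then $P_1\equiv P_2$ if and only if $\tau_1=\tau_2$, $\nu_1=\nu_2$ and $\alpha_1=\alpha_2$.*

*Measures that are not equivalent are orthogonal.*

*Proof.* See Appendix C. ∎

Since $N(\mathcal D,r)\asymp r^{-d}$, the case $S=\mathcal D$ gives Theorem 4 of Li et al. (2023) and the Euclidean results of Zhang, Anderes and Pillai. For other sets the ambient dimension does not decide the matter. The decay parameter is identifiable if the upper box dimension of $S$ exceeds four, and is not identifiable if it is below four. At dimension four the integral decides.

Interior points are not needed. If $d\ge4$, choose finite sets $X_k\subset B(x,1/k)$ with $J(X_k)\ge k$. Their union is a single convergent sequence on which all three parameters are identifiable.

### 3.3 Consistency of maximum likelihood estimation

Let $L_n(\theta)$ be the likelihood of the observations on a set $X$ of $n$ points. Let $\widehat\theta=(\widehat\tau,\widehat\alpha,\widehat\nu)$ be a measurable maximiser over $\Theta$. One exists almost surely, because $\tau$ can be profiled out and $(\alpha,\nu)$ ranges over a compact set.

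For a strongly clustered design, the Fisher information can be arbitrarily large and can change rapidly with $\nu$. We therefore avoid derivatives of the likelihood and use the following entropy bound.

**Lemma 6.** *Let $n\ge n_0$, $\theta'\in\Theta$, $R\ge1$ and $0<\varepsilon\le1$. Then $\{\theta\in\Theta:\delta_X(\theta,\theta')\le R\}$ can be covered by $C(R/\varepsilon)^6$ balls of $\delta_X$-radius $\varepsilon$.*

*Proof.* See Appendix D. ∎

**Theorem 7.** *For every $n\ge n_0$, every set $X\subset\mathcal D$ of $n$ points, every $\theta_0\in\Theta$ and every $t>0$,*
$$P_{\theta_0}\left\{\sqrt n\,|\widehat\nu-\nu_0|+\sqrt{J(X)}\,|\widehat\alpha-\alpha_0|+\frac{|\log(\widehat\tau/\tau_0)|}{T(X)}>t\right\}\le Ce^{-t/C}.$$

*Proof.* See Appendix E. ∎

Let $X_n$ consist of the first $n$ terms of any sequence of distinct points, and let $S=\bigcup_nX_n$. By the Borel–Cantelli lemma, $\widehat\nu\to\nu_0$ almost surely. Appendix C shows that $T(X_n)\to0$, so $\widehat\tau\to\tau_0$ in probability. If $J(S)=\infty$, then $J(X_n)\to\infty$ and $\widehat\alpha\to\alpha_0$ in probability. Maximum likelihood therefore recovers every parameter that Theorem 5 declares identifiable.

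The passage from metric entropy to a rate follows the general approach of Le Cam (1973) and Birgé (1983). The design-free input is provided by Lemmas 4 and 6.

### 3.4 Asymptotic normality

Let $X_n$ be sets of $n$ points, not necessarily nested, and let $q_n$ be the smallest distance between two points of $X_n$. Let $I_n$ be the Fisher information at $\theta_0$ for $\vartheta=(\log\tau,\nu,\alpha^2)$, and let $\widetilde I_n$ be its block for $(\log\tau,\nu)$.

**Theorem 8.** *Let $\theta_0$ be interior to $\Theta$, and suppose that $\log(1/q_n)=o(n^{1/4})$. The following hold under $P_{\theta_0}$.*

*(A) If $J(X_n)\to\infty$, then*
$$I_n^{1/2}(\widehat\vartheta-\vartheta_0)\Rightarrow\mathcal N(0,\mathrm I_3),\qquad 2\log\frac{L_n(\widehat\theta)}{L_n(\theta_0)}\Rightarrow\chi^2_3 .$$

*(B) Suppose that all $X_n$ lie in a set $S$ with $J(S)<\infty$. Let $\widehat\alpha$ be any statistic with values in $[\alpha_-,\alpha_+]$, and let $(\widehat\tau,\widehat\nu)$ maximise $L_n(\tau,\widehat\alpha,\nu)$. Then*
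$$\widetilde I_n^{1/2}\begin{pmatrix}\log(\widehat\tau/\tau_0)\\ \widehat\nu-\nu_0\end{pmatrix}\Rightarrow\mathcal N(0,\mathrm I_2),\qquad 2\log\frac{L_n(\widehat\tau,\widehat\alpha,\widehat\nu)}{L_n(\tau_0,\widehat\alpha,\nu_0)}\Rightarrow\chi^2_2 .$$

*Proof.* See Appendix F. ∎

For nested designs exactly one of (A) and (B) applies. For $d\le3$, part (B) always applies. It covers both the joint maximum likelihood estimate and a fixed, misspecified decay parameter. The sites need not be dense, and their spacing may vary over many orders of magnitude.

When $\nu$ is known, the separation condition can be dropped.

**Corollary 9.** *Suppose that all $X_n$ lie in a set $S$ with $J(S)<\infty$, and let $\theta_0\in\Theta$. Let $\widehat\alpha$ be any statistic in $[\alpha_-,\alpha_+]$, and let $\widehat\tau$ maximise $L_n(\tau,\widehat\alpha,\nu_0)$. Then $\sqrt n\,(\widehat\tau/\tau_0-1)\Rightarrow\mathcal N(0,2)$.*

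*Proof.* See Appendix G. ∎

With $d\le3$ and $\widehat\alpha$ constant, this is the conjecture of Li et al. (2023, Section 3.3). It is the manifold counterpart of the results of Wang and Loh (2011) and Kaufman and Shaby (2013).

## 4. Matérn under regular and random designs

Let $h_n=\sup_{x\in\mathcal D}\operatorname{dist}(x,X_n)$. We call the designs *standard* in either of two cases:

- They are quasi-uniform, meaning that $h_n/q_n$ is bounded.
- The sites are drawn independently of each other and of $Z$, from a density bounded above and away from zero on $\mathcal D$.

**Corollary 10.** *For standard designs the conclusions of Theorem 8 hold, namely (B) for $d\le3$ and (A) for $d\ge4$. The errors of the joint maximum likelihood estimate have the following orders in probability. No estimator attains a smaller order uniformly over $\Theta$.*

| | $d\le3$ | $d=4$ | $d\ge5$ |
|---|---|---|---|
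| $\nu$ | $n^{-1/2}$ | $n^{-1/2}$ | $n^{-1/2}$ |
| $\log\tau$ | $n^{-1/2}\log n$ | $n^{-1/2}\log n$ | $n^{-1/2}\log n$ |
| $\alpha$ | not estimable | $(\log n)^{-1/2}$ | $n^{2/d-1/2}$ |

*Proof.* See Appendix H. ∎

These orders agree with those found on Euclidean grids by Simas and Wallin (2026) and Castruccio (2026). In the critical dimension, the limit for the decay parameter does not depend on which standard design is used.

**Theorem 11.** *Let $\mathcal D=\mathcal M$ have dimension four, and let $\theta_0$ be interior to $\Theta$. For standard designs, with all three parameters unknown,*
$$\sqrt{\log n}\,(\widehat\alpha^2-\alpha_0^2)\Rightarrow\mathcal N\left(0,\frac{64\pi^2}{(\nu_0+2)^2V_{\mathcal M}}\right).$$

*Proof.* See Appendix I. ∎

On the unit sphere $S^4$ the variance is $24/(\nu_0+2)^2$. The constant matches the inverse Whittle information in Castruccio (2026, Remark 4) at frequency cutoff $n^{1/4}$. His Euclidean estimator approaches this value as its taper flattens. Here maximum likelihood attains it from scattered points.

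## 5. Discussion

The packing numbers of the observation set determine which Matérn parameters are identifiable, and they control the error of maximum likelihood on every design. The same proofs apply to compact manifolds and to bounded Euclidean domains.

Some restrictions remain. The observations are Gaussian and noise-free, and $(\alpha,\nu)$ is confined to a compact set. Korte-Stapff et al. (2025) allow non-Gaussian fields, while Simas and Wallin (2026) and Castruccio (2026) allow other covariance families. We have not pursued those directions. The separation condition in Theorem 8 controls a second-order remainder, and we do not claim that its exponent $1/4$ is sharp.

Prediction with an estimated smoothness is a natural next problem. So is measurement error, under which repeated nearby observations carry information that packing numbers do not record.

## Appendix A. Proof of Lemma 3

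Put $r=e^{-y/2}\le1$.

**The space $E_y$.** Let $E_y$ consist of the vectors supported on an $r$-separated subset of $X$ of size $N(y)$. For $0<t\le1$, the heat kernel satisfies (Li and Yau, 1986)
$$p_t(x,x)\ge ct^{-d/2},\qquad 0\le p_t(x,x')\le Ct^{-d/2}\exp\{-\operatorname{dist}(x,x')^2/(Ct)\}.$$
A ball of radius $kr$, $k\geq 1$, contains at most $Ck^d$ points of an $r$-separated set. So there is a constant $\kappa\in(0,1]$ such that, for $t\le t_0:=\kappa r^2$, each off-diagonal row sum of the heat kernel matrix is at most half the diagonal entry. Consequently, for $v\in E_y$,
$$p_t[v]:=\sum_{x,x'}v_xv_{x'}p_t(x,x')=\int e^{-t\lambda}d\mu_v\asymp t^{-d/2}|v|^2,\qquad t\le t_0 .$$

Let $s_1=d/2+\nu_-/2$, and use
$$\Gamma(s)e^{\psi_{\alpha,v}(s)}=\int_0^\infty t^{s-1}e^{-\alpha^2t}p_t[v]\,dt .$$
For $s\in\{s_1,s_-\}$, the integral over $(0,t_0)$ is comparable to $t_0^{s-d/2}|v|^2$. On $(t_0,\infty)$ we have $t^{s_1-1}\le t_0^{s_1-s_-}t^{s_--1}$. Hence $e^{\psi_{\alpha,v}(s_1)}\le Ct_0^{s_1-s_-}e^{\psi_{\alpha,v}(s_-)}$. By convexity, for $s\ge s_-$,
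$$\Lambda_{\alpha,s}(v)\le\frac{\psi_{\alpha,v}(s_1)-\psi_{\alpha,v}(s_-)}{s_--s_1}\le y+C .$$

**The space $F_y$.** If $r$ exceeds a small constant $r_0$, take $F_y=\mathbb R^X$ and use $\Lambda_{\alpha,s}\ge\log\alpha_-^2$. Now let $r\le r_0$, and fix an integer $m\ge s_++2$.

Take finitely many charts with smooth, compactly supported cutoffs $\omega_i$ that sum to one on $\mathcal D$. Take $\phi\in C_c^\infty((-1,1)^d)$ whose integer translates sum to one. In chart $i$, put
$$\phi_{ij}(x)=\omega_i(x)\phi(x/r-j),\qquad j\in\mathbb Z^d .$$
This function is supported in a cube $Q_{ij}$ of side $2r$, and its derivatives of order $k$ are $O(r^{-k})$. For $r_0$ small, the cubes that meet $\operatorname{supp}\omega_i$ lie in a fixed compact part of the chart.

Let $F_y$ be the set of $v$ such that
$$\sum_xv_x\phi_{ij}(x)p(x)=0$$
for all $i,j$ and all polynomials $p$ of degree at most $m$ in chart $i$. The set $X$ is covered by $N(y)$ balls of radius $r$, and each ball meets boundedly many of the supports. Hence $\operatorname{codim}F_y\le CN(y)$.

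Let $\varphi\in H^{m+1}$. The Bramble–Hilbert lemma (Brenner and Scott, 2008, Lemma 4.3.8) gives polynomials $p_{ij}$ of degree at most $m$ with
$$|\varphi-p_{ij}|_{H^k(Q_{ij})}\le Cr^{m+1-k}|\varphi|_{H^{m+1}(Q_{ij})},\qquad 0\le k\le m .$$
By the Leibniz rule and bounded overlap, $g=\sum_{i,j}\phi_{ij}(\varphi-p_{ij})$ satisfies $\|g\|_{H^m}\le Cr\|\varphi\|_{H^{m+1}}$. For $v\in F_y$ we have $\sum_xv_x\varphi(x)=\sum_xv_xg(x)$. Duality therefore gives
$$\|v\|_{H^{-m-1}}\le Cr\|v\|_{H^{-m}} .$$
Finally, $e^{\psi_{\alpha,v}(k)}\asymp\|v\|_{H^{-k}}^2$ for $k=m,m+1$. By convexity, for $s\le m$,
$$\Lambda_{\alpha,s}(v)\ge\psi_{\alpha,v}(m)-\psi_{\alpha,v}(m+1)\ge y-C .\qquad∎$$

## Appendix B. Proof of Lemma 4

Write $\delta=\delta_X(\theta,\theta')$ and $J=J(X)$. Volume comparison gives a constant $D\ge e$ such that, for $y\geq 0$,
$$N(y+1)\le DN(y),\qquad N(y)\le Ce^{dy/2}.\tag{2}$$
A change of variable gives $J=\frac12\int_0^\infty N(y)e^{-2y}dy$.

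Put $a=\log(\tau/\tau')$, $b=\nu-\nu'$ and $\gamma=\alpha^2-\alpha'^2$. Changing first the smoothness and then the decay parameter gives
$$\ell(v):=\log\frac{v^\top\Sigma_\theta v}{v^\top\Sigma_{\theta'}v}=a-b\,\bar\Lambda(v)-\gamma\,\bar B(v).$$
Here $\bar\Lambda(v)$ is the average of $\Lambda_{\alpha',u}(v)$ over $u$ between $s'$ and $s$. The quantity $\bar B(v)$ is the average, over $\tilde\alpha^2$ between $\alpha'^2$ and $\alpha^2$, of
$$-\frac{\partial\psi_{\tilde\alpha,v}(s)}{\partial(\tilde\alpha^2)}=s\exp\Big\{-\int_s^{s+1}\Lambda_{\tilde\alpha,u}(v)\,du\Big\}.$$
After enlarging $C_0$ once and for all, we have $\bar\Lambda\ge-C_0$ and $0<\bar B\le e^{C_0}$ everywhere. Lemma 3 gives
$$\begin{aligned}\bar\Lambda&\le y+C_0,&\bar B&\ge e^{-y-C_0}&&\text{on }E_y,\\ \bar\Lambda&\ge y-C_0,&\bar B&\le e^{-y+C_0}&&\text{on }F_y.\end{aligned}\tag{3}$$

Let $\#(u)$ be the number of $k$ with $|\ell_k|>u$, so that $\delta^2=\int_0^\infty2u\,\#(u)\,du$. We use two consequences of the min–max principle.

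- If $|\ell|>u$ on $U\setminus\{0\}$ for a subspace $U$, then $\ell$ has constant sign there, and $\#(u)\ge\dim U$.
- If $|\ell|\le u$ on $U\setminus\{0\}$, then $\#(u)\le2\operatorname{codim}U$.

**Part (i).** Here $a=b=0$. By (3),
$$\max_k|\ell_k|\le|\gamma|e^{C_0},\qquad \#(|\gamma|e^{C_0-y})\le2C_0N(y)\quad(y\ge0).\tag{4}$$
Integration gives $\delta^2\le C\gamma^2J$.

**Part (ii), the decay parameter.** Assume $\gamma\ne0$. Call an integer $y\ge0$ a *record* if $N(y')e^{-y'}\le N(y)e^{-y}$ for all integers $0\le y'\le y$. Every integer $y\geq 0$ has a record $\hat y\le y$ with $N(y)e^{-y}\le N(\hat y)e^{-\hat y}$. Summing a geometric series for each record, we get
$$J\le C\sum_{y=0}^\infty N(y)e^{-2y}\le C\sum_{y\text{ record}}N(y)e^{-2y}.\tag{5}$$

For an integer $j\ge0$, put $p(j)=\lceil j\log D+\log(2C_0)\rceil>j$. For a record $y\ge p(j)$, let $U_j=E_{y-j}\cap F_{y-p(j)}$. By (2) and the record property,
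$$\dim U_j\ge D^{-j}N(y)-C_0e^{-p(j)}N(y)\ge\tfrac12D^{-j}N(y).$$
On $U_j$, (3) gives
$$y-p(j)-C_0\le\bar\Lambda\le y-j+C_0,\qquad e^{j-C_0}\le e^y\bar B\le e^{p(j)+C_0}.$$

Fix integers $j_0=0$ and $j_1\ge p(0)+2C_0+1$, and a constant integer $j_2>j_1$ to be chosen below. Let $y\ge p(j_2)$ be a record, and put $u=|\gamma|e^{-y}$. We claim that $|\ell|>u$ on $U_{j_i}\setminus\{0\}$ for at least one $i\in\{0,1,2\}$.

Otherwise there are non-zero $v_i\in U_{j_i}$ with $|\ell(v_i)|\le u$ for $i=0,1,2$. Since $\bar\Lambda(v_0)-\bar\Lambda(v_1)\ge1$, comparing $\ell(v_0)$ with $\ell(v_1)$ gives
$$|b|\le Ku,\qquad K=2+e^{p(j_1)+C_0}.$$
Comparing $\ell(v_0)$ with $\ell(v_2)$ and dividing by $u$ then gives
$$e^{j_2-C_0}-e^{p(0)+C_0}\le2+K\{p(j_2)+2C_0\}.$$
The function $p$ grows linearly, so this inequality fails for a sufficiently large constant $j_2$. This proves the claim.

Thus $\#(|\gamma|e^{-y})\ge cN(y)$ for every record $y\ge p(j_2)$. Integrate $2u\,\#(u)$ over the disjoint intervals $(|\gamma|e^{-y-1},|\gamma|e^{-y})$. The records below $p(j_2)$ contribute at most a constant to (5), so $\delta^2\ge\gamma^2(cJ-C)$. Hence
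$$\sqrt J\,|\alpha-\alpha'|\le C(\delta+|\alpha-\alpha'|).$$
By (i) and the triangle inequality, $\delta_X((\tau,\alpha',\nu),\theta')\le C(\delta+|\alpha-\alpha'|)$. It therefore suffices to bound the other two terms when $\gamma=0$.

**The smoothness.** Let $j=\lceil2C_0\rceil+1$. Let $y_*$ be the largest integer with $C_0N(y_*)\le n/2$. By (2), if $n\ge n_0$, then $y_*$ exists, $y_*\ge j$, and
$$\dim F_{y_*}\ge n/2,\qquad N(y_*)\ge N(y_*-j)\ge cn.\tag{6}$$
We have $\bar\Lambda\ge y_*-C_0$ on $F_{y_*}$, and $\bar\Lambda\le y_*-C_0-1$ on $E_{y_*-j}$. So $|a-b\bar\Lambda|\ge|b|/2$ throughout one of these two spaces. Therefore $\delta^2\ge cnb^2$.

**The variance.** On $E_y$ we have $|\ell|\ge|a|-|b|(y+C_0)$. Hence
$$|a|\le\delta N(y)^{-1/2}+|b|(y+C_0)\le C\delta\{N(y)^{-1/2}+(1+y)n^{-1/2}\}.$$
Taking the infimum over $y\ge0$ gives $|a|\le C\delta\,T(X)$. ∎

## Appendix C. Proof of Theorem 5

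Choose $\Theta$ to contain both parameters. Two Gaussian measures are equivalent if the symmetrised Kullback–Leibler divergences of their finite-dimensional marginals are bounded, and are orthogonal otherwise (Hájek, 1958; Ibragimov and Rozanov, 1978, Chapter III). On $X$ this divergence is $\sum_k(\cosh\ell_k-1)$, which lies between $\delta_X^2/2$ and $\cosh\delta_X-1$. So equivalence holds exactly when $\sup_X\delta_X<\infty$, the supremum being over finite $X\subset S$.

Sufficiency of the stated conditions is trivial in (B). In (A) it follows from Lemma 4(i), because $J(X)\le J(S)$.

For necessity, choose nested $n$-point sets $X_n\subset S$ whose union is dense in $S$. Then $\lim_nN(X_n,r)\ge N(S,r')$ for all $r'>r$, so $J(X_n)\uparrow J(S)$ by monotone convergence. For fixed $k$, take $r$ to be the smaller of $1$ and the minimal distance in $X_k$. This shows that $\limsup_nT(X_n)\le k^{-1/2}$, and so $T(X_n)\to0$.

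If $\delta_{X_n}$ is bounded, Lemma 4(ii) now forces $\nu_1=\nu_2$ and $\tau_1=\tau_2$. It also forces $\alpha_1=\alpha_2$ when $J(S)=\infty$. ∎

## Appendix D. Proof of Lemma 6

Write $\|\cdot\|_F$ and $\|\cdot\|_{op}$ for the Frobenius and operator norms, and $\delta(\cdot,\cdot)$ for the Riemannian distance between positive definite matrices. We use the exponential metric increasing property (Bhatia, 2007, Section 6.1). For positive definite $G,G_1,G_2$, it states that
$$\delta(G_1,G_2)\ge\big\|\log(G^{-1/2}G_1G^{-1/2})-\log(G^{-1/2}G_2G^{-1/2})\big\|_F.\tag{7}$$

**Fixing $\alpha$.** By Lemma 4(ii), the values of $\alpha$ in the ball lie in an interval of length $CR/\sqrt{J(X)}$. By Lemma 4(i), rounding $\alpha$ to one of $CR/\varepsilon$ values moves each point by at most $\varepsilon/2$. So fix $\alpha$, and let $\mathcal S$ be a set of parameters with this $\alpha$ and with diameter at most $3R$. It suffices to cover $\mathcal S$ by $C(R/\varepsilon)^5$ sets of diameter at most $\varepsilon/2$.

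**Rescaling.** With $y_*$ as in (6), write
$$\Sigma_\theta=e^tG(s),\qquad G(s)=e^{y_*s}\Sigma_{(1,\alpha,\nu)},\qquad t=\log\tau-y_*s .$$
For $s<s'$, the logarithms of the eigenvalues of $G(s')^{-1}G(s)$ are $(s'-s)m_k$, where $m_k=\Lambda_k-y_*$ and the $\Lambda_k$ are the min–max values of $\bar\Lambda$. By (3), for $y\ge0$,
$$\Lambda_k\ge-C_0,\qquad \#\{k:\Lambda_k\le y+C_0\}\ge N(y),\qquad \#\{k:\Lambda_k<y-C_0\}\le C_0N(y).\tag{8}$$

Let $Q^2=n+\int_0^{y_*}2u\,N(y_*-u)\,du$, which does not depend on $s$ or $s'$. A subscript minus denotes the negative part. Integrating (8) gives
$$\sum_k(m_k+C_0)_-^2\le C_0Q^2,\qquad\sum_k(m_k-C_0)_-^2\ge Q^2-n .$$
Therefore, in the Euclidean norm,
$$|m_-|\le CQ,\qquad Q\le C(\sqrt n+|m_-|).\tag{9}$$

Take two points $(t,s)$ and $(t',s')$ of $\mathcal S$ with $s<s'$. Then
$$\sum_k\{t-t'+(s'-s)m_k\}^2\le9R^2,$$
and $\sqrt n(s'-s)\le CR$ by Lemma 4(ii). By (6) and (8), at least $n/2$ of the $m_k$ are $\ge-C_0$, and at least $cn$ of them are $\le C_0$. It follows that $\sqrt n|t-t'|\le CR$, a bound that is immediate when $s=s'$. The triangle inequality and (9) now give
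$$\delta(G(s),G(s'))=(s'-s)|m|\le R_1:=CR,\qquad Q(s'-s)\le CR .$$

The distance between the two points is at most $\sqrt n|t-t'|+\delta(G(s),G(s'))$. Divide the range of $t$ into $CR/\varepsilon$ intervals of length at most $\varepsilon/(4\sqrt n)$, and put $\varepsilon'=\varepsilon/8$. It remains to show that an $\varepsilon'$-separated family of the matrices $G(s)$ arising from $\mathcal S$ has at most $C(R/\varepsilon)^4$ members.

**Counting.** Let $\eta=\varepsilon'^2/(8R_1)$. By (9), the range of $s$ splits into $CR/\eta\le C(R/\varepsilon)^2$ intervals, on each of which $(s'-s)|m_-|\le\eta$ for all $s<s'$.

Let $s_0<s_1<\dots<s_K$ be members of the family in one such interval, and put $G_i=G(s_i)$ and $u_i=\delta(G_0,G_i)\le R_1$. Define
$$H=\log(G_i^{-1/2}G_0G_i^{-1/2}),\qquad H'=-\log(G_i^{-1/2}G_{i+1}G_i^{-1/2}).$$
Both matrices have Frobenius norm at most $R_1$, and their negative parts have Frobenius norm at most $\eta$. The product of two positive semidefinite matrices has non-negative trace, so $\operatorname{tr}(HH')\ge-2R_1\eta$. By (7),
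$$u_{i+1}^2\ge\|H+H'\|_F^2\ge u_i^2+\varepsilon'^2-4R_1\eta=u_i^2+\varepsilon'^2/2 .$$
Hence $K\le2R_1^2/\varepsilon'^2$. Multiplying by the number of intervals completes the proof. ∎

## Appendix E. Proof of Theorem 7

For $\xi\sim\mathcal N(0,\mathrm I_n)$ and a symmetric matrix $W$, put $\chi(W)=\xi^\top W\xi-\operatorname{tr}W$. Diagonalisation shows that $\mathbb Ee^{\chi(W)}\le e^{2\|W\|_F^2}$ when $\|W\|_F\le1/4$. So $\|\chi(W)\|_{\exp}\le C\|W\|_F$, where
$$\|Y\|_{\exp}=\inf\{c>0:\mathbb Ee^{|Y|/c}\le2\}.$$
Let $\mathcal W\ni0$ be a set of symmetric matrices of Frobenius norm at most $\eta$, whose $\varepsilon$-packing numbers are at most $K(1+1/\varepsilon)^p$. The chaining inequality (van der Vaart and Wellner, 1996, Corollary 2.2.5) gives
$$\Big\|\sup_{W\in\mathcal W}|\chi(W)|\Big\|_{\exp}\le C\int_0^{2\eta}\log\{1+K(1+1/\varepsilon)^p\}\,d\varepsilon.\tag{10}$$

Fix a base point $\theta'$, let $Z_n$ be the vector of observations, and put
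$$\Xi_\theta=\Sigma_{\theta'}^{-1/2}\Sigma_\theta\Sigma_{\theta'}^{-1/2},\qquad W_\theta=\mathrm I-\Xi_\theta^{-1},\qquad\xi=\Sigma_{\theta'}^{-1/2}Z_n .$$
Under $P_{\theta'}$ the vector $\xi$ is standard normal, and
$$2\log\frac{L_n(\theta)}{L_n(\theta')}=\chi(W_\theta)-\Phi(W_\theta),\qquad \Phi(W)=-\operatorname{tr}W-\log\det(\mathrm I-W)\ge0.\tag{11}$$
Suppose that $\theta_1$ and $\theta_2$ are within distance $K$ of $\theta'$. Factoring $\Xi_{\theta_1}^{-1/2}$ out on both sides gives
$$\|W_{\theta_1}-W_{\theta_2}\|_F\le e^{3K}\delta_X(\theta_1,\theta_2).\tag{12}$$
By Lemma 6 and (10)–(12), there is a constant $\varepsilon_0\in(0,1]$ such that, for every $\theta'$,
$$\Upsilon:=\sup_{\delta_X(\theta,\theta')\le\varepsilon_0}\frac{L_n(\theta)}{L_n(\theta')}\qquad\text{satisfies}\qquad\mathbb E_{\theta'}\Upsilon^2\le2 .$$

Let $p'$ and $p_0$ be the densities of $Z_n$ under $\theta'$ and $\theta_0$, and let $\delta=\delta_X(\theta',\theta_0)$. The function $x\mapsto\log\cosh\sqrt x$ is concave and vanishes at zero, so it is subadditive. Thus
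$$\int\sqrt{p'p_0}=\prod_k\cosh(\ell_k/2)^{-1/2}\le\cosh(\delta/2)^{-1/2}\le\sqrt2\,e^{-\delta/4}.$$
Since $\Upsilon\ge1$, for $K\ge0$ the Cauchy–Schwarz inequality gives
$$P_{\theta_0}(\Upsilon p'\ge e^{-K}p_0)\le e^K\int\Upsilon\min(p',p_0)\le e^K\Big(\int\Upsilon^2p'\Big)^{1/2}\Big(\int\sqrt{p'p_0}\Big)^{1/2}\le Ce^{K-\delta/8}.$$

By Lemma 6, the shell $k\le\delta_X(\theta,\theta_0)<k+1$ is covered by $C(k+1)^6$ balls of radius $\varepsilon_0$ centred in the shell. Summing over shells gives, for $R\ge1$,
$$P_{\theta_0}\Big\{\sup_{\delta_X(\theta,\theta_0)\ge R}L_n(\theta)\ge e^{-K}L_n(\theta_0)\Big\}\le Ce^{K-R/10}.\tag{13}$$
With $K=0$, this bounds the tail of $\delta_X(\widehat\theta,\theta_0)$. The theorem follows from Lemma 4(ii) and $|\widehat\alpha-\alpha_0|\le\alpha_+$. ∎

## Appendix F. Proof of Theorem 8

In this appendix, constants may also depend on $\theta_0$, on $S$ and on the bound $K$ below. We use (11) with base point $\theta_0$. Put
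$$J=J(X_n),\qquad Y=1+2\log_+(1/q_n),\qquad \varepsilon_n=Y/\sqrt n .$$
Then $\sqrt n\,\varepsilon_n^2\to0$ and $T(X_n)\le C\varepsilon_n$.

**Step 1: spectral multipliers.** Let $A=\alpha_0^2+\lambda$ and $s_0=\nu_0+d/2$. Define an isometry $\Pi:\mathbb R^n\to L^2$ by
$$\Pi w=\tau_0^{1/2}(\alpha_0^2-\Delta)^{-s_0/2}\sum_xv_x\delta_x,\qquad v=\Sigma_{\theta_0}^{-1/2}w .$$
For a function $g$ of $\lambda$, let $[g]=\Pi^*g(-\Delta)\Pi$, understood as a quadratic form. The map $g\mapsto[g]$ is linear and order preserving, and $[1]=\mathrm I$. Moreover,
$$|g|\le g'\ \Rightarrow\ \|[g]\|_F\le\|[g']\|_F,\qquad \|[gg']\|_F^2\le\|[g^2]\|_{op}\operatorname{tr}[g'^2].\tag{14}$$
The first statement follows by comparing diagonal entries in an eigenbasis of $[g]$. The second follows from $[gg']=(g(-\Delta)\Pi)^*\,g'(-\Delta)\Pi$.

For a unit vector $w$,
$$w^\top[A^\kappa]w=\exp\int_{s_0-\kappa}^{s_0}\Lambda_{\alpha_0,u}(v)\,du .$$
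First take $\kappa=\nu_0-\nu_->0$. Since $E_Y=\mathbb R^{X_n}$, Lemma 3 gives $\|[A^\kappa]\|_{op}\le Ce^{\kappa Y}$. Put $\Omega=1+|\log A|/Y$, so that $\Omega\le C+(\log A-Y)_+$. For fixed $K$ and large $n$ we have $\Omega^2e^{K\varepsilon_n\Omega}\le C\{1+(Ae^{-Y})^\kappa\}$.

Next take $\kappa=-2$ and $v\in F_y$. This shows that at most $C_0N(y)$ eigenvalues of $[A^{-2}]$ exceed $e^{2C_0-2y}$, and none exceeds $e^{2C_0}$. Together with (14), these observations give
$$\|[\Omega^2e^{K\varepsilon_n\Omega}]\|_{op}\le C,\qquad \|[A^{-1}]\|_F^2\le\operatorname{tr}[A^{-2}]\le CJ.\tag{15}$$

**Step 2: linearisation.** For $\theta\in\Theta$, put $a=\log(\tau/\tau_0)$, $b=\nu-\nu_0$, $\gamma=\alpha^2-\alpha_0^2$ and $\varphi=a-b\log A$. Then
$$\Xi_\theta=[g_\theta],\qquad g_\theta=e^{\varphi}(1+\gamma/A)^{-s_0-b},$$
and $1+\gamma/A$ is bounded above and away from zero. We treat the two cases together, with the following notation.

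- In case (A), let $u=(a,b,\gamma)$, $H(u)=[\varphi-s_0\gamma/A]$, $\theta^\circ=\theta_0$ and $z=I_n^{1/2}u$.
- In case (B), let $u=(a,b)$, $H(u)=[\varphi]$, $\theta^\circ=(\tau_0,\alpha,\nu_0)$ and $z=\widetilde I_n^{1/2}u$.

The formula for Gaussian Fisher information gives $|z|^2=\frac12\|H(u)\|_F^2$. By Lemma 4(i), $\delta_{X_n}(\theta^\circ,\theta_0)\le C$.

Let $\mathcal B_K$ be the set of $\theta\in\Theta$ with $|a|\le K\varepsilon_n$ and $|b|\le K/\sqrt n$, and, in case (A), also $|\gamma|\le K/\sqrt J$. On $\mathcal B_K$ we have $|\varphi|\le K\varepsilon_n\Omega$. Taylor's formula bounds the remainders as follows:
$$\text{(A)}\quad|g_\theta-1-\varphi+s_0\gamma/A|\le C\big(\varepsilon_n^2\Omega^2e^{K\varepsilon_n\Omega}+\gamma^2A^{-2}+|b\gamma|A^{-1}\big),$$
$$\text{(B)}\quad|g_\theta-g_{\theta^\circ}-\varphi|\le C\big(\varepsilon_n^2\Omega^2e^{K\varepsilon_n\Omega}+\varepsilon_n\Omega A^{-1}\big).$$
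By (14) and (15), the corresponding matrices have Frobenius norms
$$O(\sqrt n\varepsilon_n^2+J^{-1/2}+n^{-1/2})\ \text{ in (A)},\qquad O(\sqrt n\varepsilon_n^2+\varepsilon_n\sqrt J)\ \text{ in (B)}.$$
Both tend to zero. Also, $\|H(u)\|_{op}$ is $O(\varepsilon_n+J^{-1/2})$ in (A) and $O(\varepsilon_n)$ in (B). Thus, uniformly on $\mathcal B_K$,
$$\|\Xi_\theta-\Xi_{\theta^\circ}-H(u)\|_F\to0,\qquad\|H(u)\|_{op}\to0.\tag{16}$$

**Step 3: local neighbourhoods.** Move from $\vartheta_0$ by $tu$, keeping $\alpha=\alpha_0$ in case (B). The distance from $\theta_0$ is $t\|H(u)\|_F+o(t)$ as $t\downarrow0$. Apply Lemma 4(ii) and let $t\downarrow0$. In case (A) we absorb the term $|\gamma|$ on the right, using $J\to\infty$. For large $n$ this gives
$$|a|/\varepsilon_n+\sqrt n|b|+\sqrt J|\gamma|\le C\|H(u)\|_F,\tag{17}$$
where the term in $\gamma$ is omitted in case (B).

So the information matrices are invertible, and for large $n$ the set $\{|z|\le K\}$ lies in $\mathcal B_{CK}\subset\Theta$. By (16), $\delta_{X_n}(\theta,\theta_0)$ is bounded on this set. Conversely, if $\delta_{X_n}(\theta,\theta_0)$ is bounded, then Lemma 4(ii) puts $\theta$ in some $\mathcal B_K$, and (16) shows that $|z|$ is bounded.

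**Step 4: the likelihood expansion.** Work uniformly on $\{|z|\le K\}$, and in case (B) also uniformly in $\alpha$. The matrices $\Xi_\theta^{\pm1}-\mathrm I$ and $\Xi_{\theta^\circ}^{\pm1}-\mathrm I$ are bounded in Frobenius norm. By (16), the matrix
$$E:=W_\theta-W_{\theta^\circ}=\Xi_{\theta^\circ}^{-1}(\Xi_\theta-\Xi_{\theta^\circ})\Xi_\theta^{-1}$$
satisfies $\|E-H(u)\|_F\to0$ and $\|E\|_{op}\to0$.

By Lemma 6 and (12), the family of matrices $E-H(u)$ has polynomial packing numbers, uniformly in $n$. Here we also use that $H(u)$ ranges over a bounded set in a space of dimension at most three. Hence (10) gives $\sup|\chi(E)-\chi(H(u))|=o_P(1)$.

For the deterministic part, Taylor's formula gives
$$\Phi(W_\theta)-\Phi(W_{\theta^\circ})=\operatorname{tr}\{(\Xi_{\theta^\circ}-\mathrm I)E\}+\tfrac12\operatorname{tr}(\tilde\Xi E\tilde\Xi E),$$
where $\tilde\Xi=(\mathrm I-W_{\theta^\circ}-tE)^{-1}$ for some $t\in(0,1)$. Since $\|\tilde\Xi-\mathrm I\|_F$ is bounded and $\|E\|_{op}\to0$, the last term is $|z|^2+o(1)$.

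The first term vanishes in case (A). In case (B), split the spectrum of $\Xi_{\theta^\circ}$ at the threshold in (4), and write $N_S(y)=N(S,e^{-y/2})$. For every $y\geq 0$, every symmetric $E$ and either sign,
$$|\operatorname{tr}\{(\Xi_{\theta^\circ}^{\pm1}-\mathrm I)E\}|\le CN_S(y)\|E\|_{op}+C\Big(\int_y^\infty N_S(y')e^{-2y'}dy'\Big)^{1/2}\|E\|_F.\tag{18}$$
Letting $n\to\infty$ and then $y\to\infty$ shows that the first term is $o(1)$.

Define the vector $\zeta_n$ by $\chi(H(u))=2z^\top\zeta_n$ for all $u$. By (11), we have proved that, uniformly,
$$2\log\frac{L_n(\theta)}{L_n(\theta^\circ)}=2z^\top\zeta_n-|z|^2+o_P(1).\tag{19}$$
For fixed $z$, the variable $\chi(H(u))$ is a weighted sum of independent centred $\chi^2_1$ variables. Its variance is $4|z|^2$, and its largest weight tends to zero. By Lyapunov's theorem and the Cramér–Wold device, $\zeta_n$ is asymptotically standard normal.

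**Step 5: the maximiser.** In case (A), (13) gives $\delta_{X_n}(\widehat\theta,\theta_0)=O_P(1)$. In case (B), Lemma 6 and (10)–(12) give
$$\sup_\alpha|\chi(W_{\theta^\circ})|=O_P(1),\qquad\sup_\alpha\Phi(W_{\theta^\circ})=O(1).\tag{20}$$
So $L_n(\widehat\theta)\ge L_n(\tau_0,\widehat\alpha,\nu_0)\ge e^{-O_P(1)}L_n(\theta_0)$, and (13) gives the same conclusion.

By Step 3, $\widehat z=O_P(1)$. Compare $\widehat z$ with the admissible point $z=\zeta_n$ in (19), keeping $\alpha=\widehat\alpha$ in case (B). This yields $|\widehat z-\zeta_n|^2=o_P(1)$. The value of (19) at $\widehat z$ is then $|\zeta_n|^2+o_P(1)$. All the assertions follow. ∎

## Appendix G. Proof of Corollary 9

Let $\theta^\circ=(\tau_0,\widehat\alpha,\nu_0)$. The explicit formula for the maximiser gives
$$n\,\widehat\tau/\tau_0=\xi^\top\Xi_{\theta^\circ}^{-1}\xi=|\xi|^2-\chi(W_{\theta^\circ})-\operatorname{tr}W_{\theta^\circ}.$$
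Neither (18) nor (20) uses the separation condition or the interiority of $\theta_0$. By (20), the second term is $O_P(1)$. By (18) with $E=\mathrm I/\sqrt n$, the third term is $o(\sqrt n)$, uniformly in $\alpha$. Finally, $(|\xi|^2-n)/\sqrt n\Rightarrow\mathcal N(0,2)$. ∎

## Appendix H. Proof of Corollary 10

Constants may now depend on the bounds that define a standard design. Let $M_n(r)$ be the number of pairs of sites at distance less than $r$. Deleting one point from each such pair shows that $N(X_n,r)\ge n-M_n(r)$.

For quasi-uniform designs, $h_n\asymp q_n\asymp n^{-1/d}$. For random designs, $\mathbb EM_n(r)\le Cn^2r^d$, and $\operatorname{Var}M_n(r)=O(n)$ when $r\asymp n^{-1/d}$. A union bound over a net controls $h_n$. In both cases, with probability tending to one,
$$q_n\ge n^{-3/d},\qquad N(X_n,cn^{-1/d})\ge n/2,\qquad h_n\le C(\log n/n)^{1/d}.\tag{21}$$

We always have $N(X_n,r)\le\min(n,Cr^{-d})$, and $N(X_n,r)\ge cr^{-d}$ for $h_n\le r\le1$. Under (21), therefore, $T(X_n)\le Cn^{-1/2}\log n$ and
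$$J(X_n)\asymp1\ \ (d\le3),\qquad J(X_n)\asymp\log n\ \ (d=4),\qquad J(X_n)\asymp n^{1-4/d}\ \ (d\ge5).$$
Theorems 7 and 8 apply to every deterministic sequence satisfying (21). For random designs we apply them conditionally on the sites. This proves the limit laws and the upper bounds.

For the lower bounds, suppose that two parameters are at $\delta_{X_n}$-distance below a small absolute constant. By Pinsker's inequality their laws are within $1/2$ in total variation. So every estimator errs by at least half their difference, with probability at least $1/4$ under one of them.

For $\alpha$, Lemma 4(i) supplies such a pair with $|\alpha-\alpha'|\asymp J(X_n)^{-1/2}$. For $\nu$ and $\tau$, put $y_n=(2/d)\log n$, keep $\alpha$ fixed, and take $\nu-\nu'=b$ and $\log(\tau/\tau')=by_n$. Then $\delta_{X_n}^2=b^2\sum_k(\Lambda_k-y_n)^2$. By (2) and (8), for $t\ge0$,
$$\#\{k:\Lambda_k<y_n-t-C_0\}\le Cne^{-dt/2},\qquad \#\{k:\Lambda_k>y_n+t+C_0\}\le M_n(n^{-1/d}e^{-t/2}).$$
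The last quantity has expectation at most $Cne^{-dt/2}$ for random designs. For quasi-uniform designs it vanishes when $t\ge C$, and the count on its left never exceeds $n$. Thus $\sum_k(\Lambda_k-y_n)^2=O_P(n)$, with a bound that does not depend on $b$. Taking $b$ to be a small multiple of $n^{-1/2}$ gives both remaining lower bounds. ∎

## Appendix I. Proof of Theorem 11

It suffices to consider deterministic designs satisfying (21). Use the notation of Appendix F, and put $B=[A^{-1}]$. By Theorem 8(A), $\widehat\alpha^2-\alpha_0^2$ is asymptotically normal with variance $(I_n^{-1})_{33}$, where
$$\frac1{(I_n^{-1})_{33}}=\frac{s_0^2}2\min_{a,b}\big\|B-[a-b\log A]\big\|_F^2.\tag{22}$$

Let $A_l=\alpha_0^2+\lambda_l$. Weyl's law in dimension four gives $A_l^2\sim32\pi^2l/V_{\mathcal M}$. By min–max, the decreasing eigenvalues $\beta_1,\dots,\beta_n$ of $B$ satisfy $\beta_k\le A_{k-1}^{-1}$. Hence
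$$\|B\|_F^2\le\{1+o(1)\}\frac{V_{\mathcal M}\log n}{32\pi^2}.$$

For the reverse inequality we use the zeros lemma (Arcangéli et al., 2007; on manifolds, Fuselier and Wright, 2012). It states that if $s_0>d/2$, $h_n$ is sufficiently small, and $\phi\in H^{s_0}(\mathcal M)$ vanishes on $X_n$, then
$$\|\phi\|_{L^2}\le Ch_n^{s_0}\|\phi\|_{H^{s_0}}.$$
Let $\mathcal P=\Pi\Pi^*$. For every $g\in L^2$, the function $(\alpha_0^2-\Delta)^{-s_0/2}(\mathrm I-\mathcal P)g$ vanishes on $X_n$. So this operator has norm at most $Ch_n^{s_0}$. Taking adjoints gives
$$\|(\mathrm I-\mathcal P)f_l\|\le C(h_n^2A_l)^{s_0/2}.$$
By (21), the right side tends to zero uniformly for $l\le K_n:=\lceil n/\log^2n\rceil$. Therefore
$$\|B\|_F^2=\sum_{l,l'}\frac{\langle\mathcal Pf_l,f_{l'}\rangle^2}{A_lA_{l'}}\ge\sum_{l\le K_n}\frac{\|\mathcal Pf_l\|^4}{A_l^2}=\{1-o(1)\}\frac{V_{\mathcal M}\log n}{32\pi^2}.$$

Finally, let $H=[a-b\log A]$ have $\|H\|_F=1$. By (15) and (17), $\|H\|_{op}\le C\varepsilon_n\le Cn^{-1/2}\log n$. Since $\beta_k\le Ck^{-1/2}$,
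$$|\operatorname{tr}(BH)|\le\|H\|_{op}\sum_{k\le K_n}\beta_k+\Big(\sum_{K_n<k\le n}\beta_k^2\Big)^{1/2}=O\big(\sqrt{\log\log n}\big).$$
So the minimum in (22) equals $\|B\|_F^2-O(\log\log n)$. It follows that $(I_n^{-1})_{33}\sim64\pi^2/(s_0^2V_{\mathcal M}\log n)$, where $s_0=\nu_0+2$. ∎
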